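\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{prp}{\sc Proposition}[section]
\newtheorem{lem}{\sc Lemma}[section]
\newtheorem{rem}{\sc Remark}[section]
\def\Proof{{\it Proof.~}}
\def\Qed{$\blacksquare$\medskip}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\LL{\mathcal L}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\be#1{\begin{equation}\label{#1}}
\def\ee{\end{equation}}

\begin{document}

\begin{center}{\huge Essential singularities of Stokes waves}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip\bigskip

{\small\begin{center}{\bf Abstract}\end{center}
\begin{quote}Local analysis and numerical continuation have suggested that all finite singularities of a regular {\sc Stokes} wave, on all sheets of its {\sc Riemann} surface, are square-root branch points. We prove that this is false for every regular periodic gravity wave on deep water: there are essential singularities over a dense subset of the plane. Moreover, the branches of any one wave approximate every conformal map of the half-plane.
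\end{quote}}\bigskip

{\small\begin{center}\begin{tabular}{rlr}
\ref{INTRO}.&Introduction&\pageref{INTRO}\\
\ref{FIRST}.&The First Sheets&\pageref{FIRST}\\
\ref{RETURN}.&Two Return Maps&\pageref{RETURN}\\
\ref{DENSITY}.&The Distribution of Companions&\pageref{DENSITY}\\
\ref{ESSENTIAL}.&Essential Singularities&\pageref{ESSENTIAL}\\
\ref{UNIVERSAL}.&Universality&\pageref{UNIVERSAL}\\
\ref{APPA}.&Appendix A: Painlev\'e's Theorem&\pageref{APPA}\\
\ref{APPB}.&Appendix B: Fatou Coordinates&\pageref{APPB}
\end{tabular}\end{center}}\bigskip

\section{\bf Introduction}\label{INTRO}
Steady water waves may be studied from either side of the free surface. Inside the fluid one asks for existence, shape and regularity; we refer to the survey by {\sc Toland}~\cite{Toland}. Outside the fluid one asks for the singularities of the analytic continuation, which govern the decay of the {\sc Fourier} coefficients and the formation of the corner of the highest wave. This paper is concerned with the second question.

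By a {\it wave} we mean a conformal map $z(w)$ of the half-plane $\Im w<0$ such that $z(w)-w$ is $2\pi$-periodic, bounded and non-constant, $z$ is holomorphic with $z'\ne0$ also on the real axis, and {\sc Bernoulli}'s condition
\be{BERN}\frac1{2|z'(w)|^2}+g\,\Im z(w)=0\quad(w\in\R)\ee
holds with some constant $g>0$. By a theorem of {\sc Lewy}~\cite{Lewy} this includes every {\sc Stokes} wave on deep water whose crest is not a stagnation point. Neither symmetry nor small amplitude is assumed.

{\sc Grant}~\cite{Grant} discovered that the singularity above the crest has exponent $1/2$, and not the exponent $2/3$ of the highest wave. This was confirmed by {\sc Schwartz}~\cite{Schwartz} and {\sc Tanveer}~\cite{Tanveer}; for rigorous work on the first sheet see {\sc Plotnikov} and {\sc Toland}~\cite{PT}. {\sc Lushnikov}~\cite{Lushnikov} and {\sc Crew} and {\sc Trinh}~\cite{CT} continued the wave onto many further sheets, by local expansions and by computation, and found square-root branch points there too. The resulting picture is an infinitely sheeted surface with singularities of only this one kind over the finite plane. As far as we know, the picture has been neither proved nor refuted.

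We shall show that it is wrong for every wave. Over a dense set of points there are singularities in each neighbourhood of which $z'$ assumes all complex values with at most two exceptions (Theorem~\ref{MAIN}). In addition, every univalent function on either half-plane is a limit of branches of $z$ (Theorem~\ref{UNIV}). Both results rest on a density theorem (Theorem~\ref{DENSE}). Its proof compares two return maps near infinity, an idea familiar from the theory of polynomial foliations, see \cite{IY}. The density theorems of that theory concern generic equations, whereas here the equation is built from a given wave. Two classical tools are proved, in the form we need, in Appendices A and B.

It is convenient to put
$$x=igw,\quad A(x)=ig\,z(w),\quad B(x)=\overline{A(-\bar x)},\quad\omega=2\pi ig.$$
Then $A$ and $B$ are holomorphic with non-zero derivative on $\Re x\ge0$ and $\Re x\le0$, respectively, and
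$$A(x+\omega)=A(x)+\omega,\qquad B(x+\omega)=B(x)-\omega.$$
Since $B(x)+x$ is a holomorphic function of $e^{x/g}$ on the closed unit disc, there is some $M>0$ such that
\be{BOUNDS}|B(x)+x|\le M,\quad|1/B'(x)|\le M,\quad B'(x)=-1+O(e^{\Re x/g})\qquad(\Re x\le0).\ee
Condition (\ref{BERN}) says that near the imaginary axis $(F,G)=(A,B)$ solves
\be{EQ}(F+G)F'G'=-1.\ee
A {\it branch} is any pair $(F,G)$ obtained from $(A,B)$ by simultaneous analytic continuation. Every branch solves (\ref{EQ}), and its first component gives a branch of $z$. The {\it translation} and the {\it reflection}
$$(F,G)\mapsto\big(F(x-\omega)+\omega,\;G(x-\omega)-\omega\big),\qquad(F,G)\mapsto\big(\overline{G(-\bar x)},\;\overline{F(-\bar x)}\big)$$
fix $(A,B)$, and therefore permute the branches.

\section{\bf The First Sheets}\label{FIRST}
On $\Re x\le0$ the function $B$ is known, and $A$ is one of the solutions to the {\sc Abel} equation
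\be{ABEL}F'=-\frac1{DB'},\qquad D=F+B.\ee
By Lemma~\ref{PAINLEVE} in Appendix A, continuation within this half-plane meets square-root branch points only. To find anything else we have to cross the imaginary axis repeatedly. We shall do so with large values of $D$.

\subsection{\it Large and bounded solutions}Set $R=10M$.

\begin{lem}\label{ESCAPE}Let $F$ solve {\rm(\ref{ABEL})} near $x_1$, where $\Re x_1\le0$ and $D_1=D(x_1)$ satisfies $|D_1|\ge R$. Let $|e|=1$, $\Re e\ge0$ and $\Re(\bar eD_1)\ge0$. Then $F$ admits continuation along the ray $x=x_1-se$, $s\ge0$, and
$$|F(x)-F(x_1)|\le2M\log(1+s/|D_1|).$$
In particular, $D=se+O(\log s)$ as $s\to\infty$.\end{lem}

\Proof As long as $|D|\ge\frac12(|D_1|+s)$ holds, the estimate follows from (\ref{ABEL}) and (\ref{BOUNDS}), and its right hand side is at most $s/5$. Hence
$$|D|\ge|D_1+se|-2M-s/5\ge(1/\sqrt2-1/5)(|D_1|+s).$$
Since $1/\sqrt2-1/5>1/2$, the assumed inequality persists on the whole ray. \Qed

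\begin{lem}\label{UNIQUE}On any ray $x=x_1-se$ with $\Re x_1\le0$ and $\Re e>0$, equation {\rm(\ref{ABEL})} has at most one holomorphic solution for which $D$ is bounded.\end{lem}

\Proof For every solution, $\Phi=(D-1)e^F$ satisfies $\Phi'=e^F(B'-1/B')$. If $D$ is bounded, then $|e^F|\asymp e^{\Re x}$ and $\Phi\to0$. Integrating from infinity we obtain $\Phi=O(e^{(1+1/g)\Re x})$, and so $D\to1$. Two such solutions satisfy
$$(F_1-F_2)'=\frac{F_1-F_2}{D_1D_2B'}=(-1+o(1))(F_1-F_2).$$
Thus the bounded function $F_1-F_2=D_1-D_2$ would grow exponentially if it were not zero. \Qed

\subsection{\it A branch on a sector}The next result is the only place where we use that the wave is not flat.

\begin{prp}\label{SECTOR}Some continuation of $A$ within $\Re x\le0$ reaches a point where $|D|\ge R$. Moreover, there is a branch $(A,G)$ over $\Re x>0$ on which $D=A+G$ may be used as a coordinate ranging over
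$$\Omega=\{D:|\arg D|\le\pi/4,~\Re D\ge d\}\quad(d~{\rm large}),$$
and such that, with some constant $\beta$,
\be{GASYM}b(D)=\frac{dG}{dD}=-\frac1D+O(|D|^{-2}),\qquad G=-\log D+\beta+O(|D|^{-1}).\ee\end{prp}

\Proof Suppose that $A$ is entire. Then $D=A+B$ is $\omega$-periodic, and Lemma~\ref{ESCAPE} with $e=i$ or $e=-i$ shows that $|D|<R$ on $\Re x\le0$. Thus $A(x)-x$ is bounded on $\C$, hence constant, which was excluded. Therefore $A$ has a square-root branch point in $\Re x<0$, and we obtain two distinct continuations at some nearby point $x_1$. By Lemma~\ref{PAINLEVE}\,{\bf c.} both extend along a common ray $x_1-se$ with $\Re e>0$. By Lemma~\ref{UNIQUE} one of them reaches $|D|\ge R$.

We now apply Lemma~\ref{ESCAPE} along three long segments, with $e=\pm i$, $e=e^{\pm\pi i/4}$ and $e=1$ in turn. This leads to a point $x_2$ with $|D(x_2)|\ge R$ and $|\arg D(x_2)|<\pi/6$, from which the lemma applies to all $e$ with $|\arg e|\le\pi/3$. By reflection we obtain a branch $(A,G)$ on some sector $|\arg(x-x_3)|\le\pi/3$, with
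$$D=x+O(\log|x|),\qquad G'=-\frac1{DA'}=-\frac1D+O(|x|^{-2}),\qquad D'=1+O(|x|^{-1}).$$
On a remote translate of the sector, $\Re D'>0$ holds. There $D$ is univalent, and its image contains $\Omega$ if $d$ is large. This gives (\ref{GASYM}). \Qed

\section{\bf Two Return Maps}\label{RETURN}
\subsection{\it Companions}Given a branch $(F,G)$ at some point, we call $\tilde F$ a {\it companion} of $F$ if $(\tilde F,G)$ is also a branch at this point. Companions of $G$ are defined in the same way. Any two solutions $(F,G)$ and $(\tilde F,G)$ to (\ref{EQ}) are related by
\be{COMP}(\tilde F+G)\,d\tilde F=(F+G)\,dF.\ee

For $a\in\C_0=\C\setminus\{-B(0)\}$ let $F_a$ be the solution to (\ref{ABEL}) with $F_a(0)=a$. We write $a\sim a'$ if, for some $n\in\Z$, the pair $(F_a,B)$ can be continued along some path in $\C$ from $0$ to $-n\omega$, and ends as
$$\big(F_{a'}(x+n\omega)-n\omega,\;B(x)\big).$$
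This is an equivalence relation, and the final value of $D$ is $a'+B(0)$. Let $K$ be the closure in $\C_0$ of the set of all $a$ such that $(F_a,B)$ is a branch. Continuation along a fixed path depends continuously on the initial value, and translations permute the branches. Hence
\be{INV}a\in K{\rm~and~}a\sim a'\quad{\rm imply}\quad a'\in K.\ee

\subsection{\it One period along the surface}
\begin{lem}\label{PERIOD}For $|a|$ large, $a\sim S(a)$ holds, where $S$ is holomorphic and
\be{SMAP}S(a)=a+\omega-\omega/a+O(|a|^{-2})\quad(a\to\infty).\ee\end{lem}

\Proof For $|a|$ large, $F_a$ extends along the segment from $0$ to $-\omega$ with $D=a+O(1)$. Thus
$$S(a)=F_a(-\omega)+\omega=a+\omega-\frac1a\int_0^{-\omega}\frac{dx}{B'(x)}+O(|a|^{-2}).$$
The integrand is $\omega$-periodic and holomorphic on $\Re x\le0$, and tends to $-1$ as $\Re x\to-\infty$. The integral therefore equals $\omega$. \Qed

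\subsection{\it An excursion to great depth}The second map comes from following a large solution over the branch in Proposition~\ref{SECTOR}, around one of its own branch points, and back again. On the scale $|a|$ the orbit is close to a conic, whose parameter $r$ varies slowly. We need its total variation up to $o(1)$.

\begin{prp}\label{FLIP}There is a constant $c$ with the following property. Let $\sigma=\pm1$ and $a=\sigma i\rho$, where $|\arg\rho|\le\pi/8$ and $|\rho|$ is large. Then $a\sim a^*$ holds for some
$$a^*=-a+2\log\rho+c+o(1),$$
uniformly as $\rho\to\infty$.\end{prp}

\Proof Fix a path $\gamma$ that leads from $(A,B)$ at $x=0$ to the point $D=d$ of the branch $(A,G)$ in Proposition~\ref{SECTOR}. In this proof $D$ always means the coordinate $A+G$. We continue $F=F_a$ together with $B$ along $\gamma$, which changes its value by $O(1/|\rho|)$, and we set $E=F+G$. By (\ref{COMP}),
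\be{DE}\frac{dF}{dD}=\frac{D(1-b(D))}E,\quad{\rm equivalently}\quad D\,dD-E\,dE=(D-E)\,dG.\ee
On the convex set $\Omega_\rho=\Omega\cap\{|D|\le2|\rho|^{1/4}\}$ we have $G=O(\log|\rho|)$. The first equation (\ref{DE}) thus shows:
\begin{itemize}\item[$(*)$] a solution with $|F|\ge|\rho|/2$ at one point of $\Omega_\rho$ is holomorphic on $\Omega_\rho$, and is constant there up to $O(|\rho|^{-1/2})$.\end{itemize}

We introduce new variables by
$$D=r\sin\phi,\qquad E=\sigma ir\cos\phi.$$
Then $r^2=D^2-E^2$, and the second equation (\ref{DE}) becomes
\be{DR}dr=-\sigma ie^{\sigma i\phi}\,dG.\ee
Solving for the derivatives we find
\be{DPHI}\frac{dD}{d\phi}=\frac{r\cos\phi}{1+\sigma ie^{\sigma i\phi}\,b(D)\sin\phi},\qquad\frac{dr}{d\phi}=-\sigma ie^{\sigma i\phi}\,b(D)\frac{dD}{d\phi}.\ee

Put $\phi_0=|\rho|^{-3/4}$. On $\Omega_\rho$ we have $-\sigma iE=\rho+O(\log|\rho|)$. By {\sc Rouch\'e}'s theorem the equation $D=-\sigma iE(D)\tan\phi_0$ has a root in $|D-\rho\tan\phi_0|<1$. Our solution therefore passes through a point with $\phi=\phi_0$ and $r=\rho+O(\log|\rho|)$.

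From there we integrate (\ref{DPHI}) over the real interval $\phi_0\le\phi\le\pi-\phi_0$. We may assume $|b|\le2/|D|\le1/2$ on $\Omega$, so that $|dr/d\phi|\le4/\sin\phi$ as long as $D\in\Omega$. It follows that
$$r=\rho+O(\log|\rho|),\qquad D\in\Omega,\qquad|D|\ge\tfrac12|\rho|^{1/4}$$
hold on the whole interval. By (\ref{GASYM}), uniformly on this interval,
\be{GPHI}G=-\log\rho-\log\sin\phi+\beta+o(1).\ee
Both $E$ and $dD/d\phi$ vanish at $\phi=\pi/2$ only. After a small detour around this point in the complex $\phi$-plane we thus have an analytic continuation of $F$ along a path in $\Omega$. It ends in $\Omega_\rho$ with $F=-a+O(\log|\rho|)$. Using $(*)$ we return to $D=d$, and then along $\gamma$ to $x=0$. Since $x$ and $G$ are single-valued on $\Omega$, the second component returns to $B$. The final value $a^*$ of $F$ therefore satisfies $a\sim a^*$.

To compute $a^*$ we set $J=\sigma ir-e^{\sigma i\phi}G$. From $|\rho|\phi_0^2\to0$ and $(*)$ we obtain
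$$J(\phi_0)=E-G+o(1)=a+o(1),\qquad J(\pi-\phi_0)=G-E+o(1)=-a^*+o(1).$$
On the other hand, (\ref{DR}) gives $dJ=-\sigma ie^{\sigma i\phi}G\,d\phi$. The main term in (\ref{GPHI}) is symmetric about $\pi/2$, hence
$$a+a^*=\int_0^\pi(\log\rho+\log\sin\phi-\beta)\sin\phi\,d\phi+o(1).$$
This is the assertion, with $c=2\log2-2-2\beta$. \Qed

\section{\bf The Distribution of Companions}\label{DENSITY}
\begin{thm}\label{DENSE}Let $(F,G)$ be any branch at any point $x_1$. Then the values at $x_1$ of the companions of $F$ are dense in $\C$, and so are those of the companions of $G$.\end{thm}

\Proof We first show that $K=\C_0$. For $\sigma=\pm1$ let $V_\sigma$, $W_\sigma$ and $\Theta_\sigma$ be the half-plane, the sector and the {\sc Fatou} coordinate which Lemma~\ref{FATOU} in Appendix B attaches to the map (\ref{SMAP}). For every $u\in\C$, the points $u+\sigma n\omega$ eventually lie in $W_\sigma$. By Lemma~\ref{PERIOD} and (\ref{INV}), either all or none of their preimages under $\Theta_\sigma$ belong to $K$. Let $K_\sigma$ be the set of those $u$ for which they do. It is closed and $\omega$-periodic, and for $a\in V_\sigma$ we have
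$$a\in K\quad{\rm if~and~only~if}\quad\Theta_\sigma(a)\in K_\sigma.$$
We combine Proposition~\ref{FLIP} with $\Theta_\sigma(a)=a+\log(-\sigma ia)+o(1)$. To each large $u\in K_\sigma\cap W_\sigma$ this assigns some
\be{USTAR}u^*\in K_{-\sigma},\qquad u^*=-u+4\log(-\sigma iu)+c+o(1)\quad(u\to\infty).\ee

{\bf a.} {\it Both sets $K_\sigma$ are non-empty.} Suppose that some continuation of $F_a$ within $\Re x\le0$ reaches $|D|\ge R$. By Lemma~\ref{ESCAPE} we can make $|\Im D|$ arbitrarily large by moving vertically. A path of bounded length then leads to a point of $\omega\Z$, and changes $D$ by a bounded amount. Thus
\be{REACH}a\sim a'\quad{\rm for~some~}a'\in V_1\cup V_{-1}.\ee
By Proposition~\ref{SECTOR} this applies to $a=A(0)\in K$. Hence one of the sets $K_\sigma$ is non-empty, and by (\ref{USTAR}) so is the other.

{\bf b.} {\it $K_\sigma$ is invariant under real translations.} Let $u\in K_\sigma$ and $\lambda>0$. We apply (\ref{USTAR}) to $u+\sigma n\omega$ and use periodicity to obtain points
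$$u_n=-u+4\log(2\pi gn)+c+o(1)\in K_{-\sigma}\quad(n\to\infty).$$
With $m=[\lambda n]$, the point $u_n-\sigma m\omega$ lies in $W_{-\sigma}$ for $n$ large. A second application of (\ref{USTAR}) yields
$$-u_n+4\log(2\pi gm)+c+o(1)=u+4\log\lambda+o(1)\in K_\sigma.$$
Since $K_\sigma$ is closed, it contains $u+4\log\lambda$.

{\bf c.} {\it $K_\sigma=\C$.} By {\bf b.} we have $K_\sigma=\R+iI_\sigma$, where $I_\sigma\subset\R$ is closed and $2\pi g$-periodic. For $v\in I_\sigma$ and $|\alpha|<\pi/16$ the points
$$u=iv+\sigma n\omega(1+i\tan\alpha)$$
lie in $K_\sigma\cap W_\sigma$ for $n$ large, and $\arg(-\sigma iu)\to\alpha$. Taking imaginary parts in (\ref{USTAR}) we find $-v+4\alpha+\Im c\in I_{-\sigma}$. We repeat this with $\alpha=0$ and obtain $v-4\alpha\in I_\sigma$. Thus $I_\sigma$ is also open, and $I_\sigma=\R$ by {\bf a.}

{\bf d.} {\it Conclusion.} We now know that $V_1\cup V_{-1}\subset K$. By Lemma~\ref{PAINLEVE}\,{\bf b.}, almost every $F_a$ extends along the negative real axis. By Lemma~\ref{UNIQUE} all of these, with at most one exception, reach $|D|\ge R$. Then (\ref{REACH}) and (\ref{INV}) give $a\in K$, and so $K=\C_0$.

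Finally, let $(F,G)$ arise from $(A,B)$ by continuation along some polygon from $0$ to $x_1$. On this polygon the second component has non-zero derivative, by (\ref{EQ}). Lemma~\ref{PAINLEVE}\,{\bf b.}, applied in both directions, shows that continuation of first components along the polygon is a homeomorphism between dense open sets of initial and final values. It maps companions to companions, which proves the assertion for $F$. The assertion for $G$ follows by reflection. \Qed

\section{\bf Essential Singularities}\label{ESSENTIAL}
Suppose that $z$ can be continued along some path $w(t)$, $0\le t<\infty$, which tends to $w_0\in\C$. The {\it $\delta$-neighbourhood} of the end of this path consists of all function elements that can be reached from its tail by continuation within $|w-w_0|<\delta$. We say that the path defines an {\it essential singularity over $w_0$} if, in every such neighbourhood, $z'$ assumes every complex value with at most two exceptions. At a regular point, a pole or an algebraic branch point, by contrast, $z'$ has a finite or infinite limit.

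\begin{thm}\label{MAIN}Every wave has essential singularities over a dense subset of $\C$.\end{thm}

\Proof {\bf a.} {\it A branch point of $G$.} By Lemma~\ref{PAINLEVE}\,{\bf c.} and reflection, branches exist at a dense set of points $x_1$. Let $(F,G)$ be one of them. For fixed $F$, equation (\ref{EQ}) may be written as
$$dx/dG=-(F(x)+G)F'(x).$$
This equation is regular at $(x,G)=(x_1,-F(x_1))$, and all nearby integral curves cross $F(x)+G=0$ transversally. By Theorem~\ref{DENSE} we may replace $G$ by a companion whose graph lies on one of these curves. It crosses $F+G=0$ over some point $x_0$, which is as close to $x_1$ as we please.

On this curve $s=F+G$ is a local coordinate, $x-x_0$ has a double zero at $s=0$, and
$$\frac{dF}{ds}=-s\,k(s),\qquad k(s)=\frac{F'(x)^2}{1-sF'(x)^2},\qquad k_0=k(0)\ne0.$$
For small $s\ne0$ the pair $(F,G)$ is a branch.

{\bf b.} {\it Re-scaling.} For $\tilde F=F+\eta$, equation (\ref{COMP}) takes the form
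\be{SN}(s+\eta)\,d\eta=k(s)\,s\,\eta\,ds.\ee
We substitute $\eta=1/(k_0\zeta)$ and $s=(u-1)\eta$, and obtain
\be{UEQ}\frac{du}{d\zeta}=h(\zeta,u)=\frac{k_0}{k(s)}\,\frac u{1-u}+\frac{u-1}\zeta,\qquad\tilde F'(x)=F'(x)\Big(1-\frac1u\Big).\ee
As $\zeta\to\infty$ we have $s\to0$, $x\to x_0$ and $h(\zeta,u)\to u/(1-u)$, locally uniformly on $u\ne1$. Where $u\ne0,1$, the variable $x$ is a local coordinate on the solution. The zeros of $u$ are isolated, since $h(\zeta,0)\ne0$, and we shall tacitly pass them by small detours.

Consider the ray $\zeta=te^{3\pi i/4}$, $t\ge t_0$. If $t_0$ is large, then $d|u|/dt<0$ holds on this ray whenever $|u|=1/10$. Thus every solution whose initial value $u_0$ at $t=t_0$ satisfies $|u_0|<1/10$ exists on the whole ray and remains in this disc.

From the point $te^{3\pi i/4}$ we next follow the solution horizontally to the right. On this half-line $L_t$ we have $|\zeta|\ge t/\sqrt2$, hence $\Re h_u\ge1/2$ for $|u|\le1/10$. The difference of two distinct solutions grows exponentially as long as both lie in the disc, so at most one solution stays there on all of $L_t$. Consequently at most one $u_0$ has this property for all large $t$. We call the remaining $u_0$ in $0<|u_0|<1/10$ {\it admissible}.

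The solutions with admissible $u_0$ cover a non-empty open set of points $(s,\eta)$. By Theorem~\ref{DENSE} this set meets the graph of some companion $\tilde F$ of $F$. We fix the corresponding solution $u$. The ray $\arg\zeta=3\pi/4$ then provides a path of continuation for $\tilde F$ on which $x\to x_0$.

{\bf c.} {\it The values of $\tilde F'$.} There are $t_n\to\infty$ and first points $\zeta_n\in L_{t_n}$ at which $|u(\zeta_n)|=1/10$. We may assume $u(\zeta_n)\to u_*$. Then $u(\zeta_n+\tau)$ tends to the solution $U(\tau)$ of
$$\frac{dU}{d\tau}=\frac U{1-U},\qquad U(0)=u_*,$$
uniformly near any compact path along which $U$ can be continued with $U\ne1$.

Let $\lambda\ne0,F'(x_0)$ be given, and define $u_\lambda\ne0,1$ by $F'(x_0)(1-1/u_\lambda)=\lambda$. We join $u_*$ to $u_\lambda$ in $\C\setminus\{0,1\}$. Then $\tau=\int(1-U)\,dU/U$ describes a path along which $U$ is continued to the value $u_\lambda$. By (\ref{UEQ}) and {\sc Hurwitz}' theorem, for all large $n$ the function $\tilde F'$ assumes the value $\lambda$ near the end of the corresponding path $\zeta_n+\tau$. On the way from $t_ne^{3\pi i/4}$ to this point, $u$ is uniformly bounded and $\zeta$ tends uniformly to infinity, so that $x\to x_0$ uniformly. These $\lambda$-points thus lie in arbitrarily small neighbourhoods of the end of our path. Since $\tilde F'(x)=z'(w)$ on the branch in question, the theorem is proved. \Qed

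\begin{rem}\rm On the ray $\arg\zeta=3\pi/4$ we have $d|u|/dt\le-|u|/2+O(1/t)$, hence $u\to0$ and $\eta\sim-s$. Along the defining path, $z$ therefore behaves like $z_0+C(w-w_0)^{1/2}$ with $C\ne0$. A dominant balance with a power law cannot distinguish these singularities from square-root branch points.\end{rem}

\begin{rem}\rm Parts {\bf b.} and {\bf c.} apply to every square-root branch point of $G$ at which $F$ is regular with $F'\ne0$. By reflection, there is in particular an essential singularity over the mirror image of {\sc Grant}'s branch point. The proof gives no bound for the number of sheets that have to be traversed to reach it.\end{rem}

\section{\bf Universality}\label{UNIVERSAL}
\begin{thm}\label{UNIV}Let $z$ be any wave, and let $T$ be holomorphic and univalent on $\Im w<0$ or on $\Im w>0$. Then to every compact subset $Q$ of this half-plane and every $\epsilon>0$ there is a branch of $z$ that is holomorphic on $Q$ and satisfies $|z-T|<\epsilon$ there.\end{thm}

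\Proof We pass to the variable $x$, and may assume that $Q$ is a closed disc with centre $x_*$. Consider the functions that are holomorphic near $Q$ and have non-zero derivative on $Q$, with the topology of uniform convergence of $F$ and $F'$ on $Q$. In this space let $\LL$ be the closure of the set of first components of those branches that are holomorphic on $Q$, and define $\LL^*$ in the same way for second components. For any solution $(F,G)$ to (\ref{EQ}) on $Q$,
\be{EXCH}F\in\LL\quad{\rm if~and~only~if}\quad G\in\LL^*.\ee
Indeed, if first components $F_n$ tend to $F$, then by Theorem~\ref{DENSE} there are branches $(F_n,G_n)$ at $x_*$ with $G_n(x_*)\to G(x_*)$. By continuous dependence along the radii of $Q$, the functions $G_n$ are eventually holomorphic on $Q$ and tend to $G$. The converse is proved in the same way. Applying (\ref{EXCH}) twice, we see that $\LL$ is invariant under the passage from $F$ to $\tilde F$ in (\ref{COMP}). Let $F\in\LL$.

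{\bf a.} {\it Affine maps.} For large $p$, the solution $G$ with $G(x_*)=p$ equals $p+O(1/|p|)$ on $Q$. Given $\lambda\ne0$ and $\mu$, we solve (\ref{COMP}) with $\tilde F(x_*)=(1/\lambda-1)p+\mu$. Then $\tilde F+G=p/\lambda+O(1)$, and $\tilde F'\to\lambda F'$ as $p\to\infty$. The case $\lambda=1$ shows that $\LL$ is invariant under adding constants. The general case then gives $\lambda F\in\LL$.

{\bf b.} {\it Square-root maps.} Let $p\notin F(Q)$, and let $F_1$ be holomorphic near $Q$, omit $p$ on $Q$, and be such that $(F_1-p)^2-(F-p)^2$ is constant. We claim that $F_1\in\LL$. By {\bf a.} we may start from $\lambda F$. With $G=\lambda\hat G$ and $\tilde F=\lambda\hat F$, equations (\ref{EQ}) and (\ref{COMP}) read
$$\hat G'=-\frac1{\lambda^3(F+\hat G)F'},\qquad(\hat F+\hat G)\hat F'=(F+\hat G)F'.$$
We prescribe $\hat G(x_*)=-p$ and $\hat F(x_*)=F_1(x_*)$. As $\lambda\to\infty$ we obtain $\hat G\to-p$ and $\hat F\to F_1$. Since $\hat F\in\LL$, the claim follows.

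{\bf c.} {\it Flows.} We say that a holomorphic vector field $X(\xi)$ on some open set {\it preserves} $\LL$ if its flow $\Psi_t$ satisfies $\Psi_\tau\circ F\in\LL$ whenever $F\in\LL$ and $\Psi_t$ is defined on $F(Q)$ for $0\le t\le\tau$. The flow of $q/(\xi-p)$ satisfies $(\Psi_t(\xi)-p)^2=(\xi-p)^2+2qt$, so this field preserves $\LL$ by {\bf b.}

We now argue as {\sc Anders\'en} and {\sc Lempert}~\cite{AL} do for automorphisms of $\C^n$. Since $\LL$ is closed, the property passes to finite sums by {\sc Lie}'s product formula $\Psi_\tau^{X+Y}=\lim_{n\to\infty}(\Psi^X_{\tau/n}\circ\Psi^Y_{\tau/n})^n$. It also passes to limits that are uniform near the compact set swept out by $F(Q)$. Near any compact set, {\sc Riemann} sums for {\sc Cauchy}'s integral approximate a given holomorphic field by sums $\sum q_j/(\xi-p_j)$. Thus every holomorphic field preserves $\LL$. By piecewise constant approximation in $t$, so does every holomorphic field that depends continuously on $t$.

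{\bf d.} {\it Conclusion.} Let $F$ be any function that is univalent on some open disc containing $Q$, and set
$$F_t(x)=\frac{F(x_*+t(x-x_*))-F(x_*)}{tF'(x_*)}\quad(0<t\le1),\qquad F_0(x)=x-x_*.$$
These functions are univalent on that disc, and they are transported by the field $X_t=(\partial F_t/\partial t)\circ F_t^{-1}$. By {\bf c.}, used in both directions of time, and by {\bf a.}, the function $F$ belongs to $\LL$ if and only if the identity does. Hence $\LL$ contains all such univalent functions as soon as it contains one.

If $Q$ lies in $\Re x>0$, then $A\in\LL$. Indeed, by Theorem~\ref{DENSE} there are branches $(A,G)$ at $x_*$ with $|G(x_*)|$ arbitrarily large, and these are holomorphic on $Q$. This settles the first half-plane. If $Q$ lies in $\Re x<0$, reflection shows that $\LL^*$ contains $1-x$. The pair $(x,1-x)$ solves (\ref{EQ}), so the identity belongs to $\LL$ by (\ref{EXCH}). \Qed

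\begin{rem}\rm In particular, any one wave approximates on its other sheets the uniform flow and every other wave, of whatever height.\end{rem}

\section{\bf Appendix A: Painlev\'e's Theorem}\label{APPA}
The first part of the following lemma is a special case of {\sc Painlev\'e}'s theorem on first order equations, see {\sc Hille}~\cite{Hille}, Chapter~3.

\begin{lem}\label{PAINLEVE}Consider the equation $F'=-1/((F+G)G')$ along polygonal paths on which $G$ is holomorphic with $G'\ne0$.
\begin{itemize}
\item[{\bf a.}] The continuation of a solution can end only at a square-root branch point, and $F+G\to0$ there.
\item[{\bf b.}] The initial values for which continuation along a given compact polygon is possible form an open set whose complement has measure zero.
\item[{\bf c.}] A given solution at $x_1$ meets a branch point on at most countably many rays from $x_1$.
\end{itemize}\end{lem}

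\Proof Let $D=F+G$, and suppose that the continuation ends at $\xi$. If $|D|$ were bounded away from zero, then $F'$ would be bounded and $F$ would extend to $\xi$. Thus $\liminf|D|=0$. Since $(D^2)'=2DG'-2/G'$ is bounded where $|D|\le1$, even $D\to0$ holds. The graph of $F$ therefore lies on the integral curve of the regular equation $dx/dF=-(F+G(x))G'(x)$ through $(\xi,-G(\xi))$, namely
$$x-\xi=-\tfrac12G'(\xi)(F+G(\xi))^2+\cdots.$$
This proves {\bf a.}

At most two solutions end at any given point $\xi$ of the polygon, and their initial values depend, locally, holomorphically on $\xi$. The exceptional initial values thus lie on countably many rectifiable arcs. Together with continuous dependence this proves {\bf b.}

If a ray meets its first branch point at distance $\ell$, then on all neighbouring rays the solution extends to some fixed distance greater than $\ell$. The directions in {\bf c.} are thus strict local minima of a function of the angle, and these are countable. \Qed

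\section{\bf Appendix B: Fatou Coordinates}\label{APPB}
We recall the standard construction at a parabolic fixed point, see {\sc Milnor}~\cite{Milnor}, \S10.

\begin{lem}\label{FATOU}Let $S$ be holomorphic for large $|a|$ and satisfy {\rm(\ref{SMAP})}, and let $\sigma=\pm1$. If $R_1$ is large, then $S^\sigma$ maps $V_\sigma=\{a:\sigma\,\Im a>R_1\}$ into itself, and there is a univalent function $\Theta_\sigma$ on $V_\sigma$ such that
$$\Theta_\sigma\circ S^\sigma=\Theta_\sigma+\sigma\omega,\qquad\Theta_\sigma(a)=a+\log(-\sigma ia)+O(1/|a|).$$
Its image contains $W_\sigma=\{u:|\arg(-\sigma iu)|\le\pi/16,~|u|\ge R_2\}$ if $R_2$ is large.\end{lem}

\Proof We have $S^\sigma(a)=a+\sigma\omega(1-1/a)+O(|a|^{-2})$. Hence $V_\sigma$ is invariant, and the iterates $a_n=S^{\sigma n}(a)$ satisfy $|a_n|\ge\kappa(|a|+n)$ for some $\kappa>0$. The function $L(a)=a+\log(-\sigma ia)$ satisfies
$$L(S^\sigma(a))=L(a)+\sigma\omega+O(|a|^{-2}).$$
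Thus $\Theta_\sigma(a)=\lim_{n\to\infty}(L(a_n)-\sigma n\omega)$ exists, solves the functional equation, and equals $L(a)+O(1/|a|)$. After increasing $R_1$, {\sc Cauchy}'s estimate gives $\Re\Theta_\sigma'>0$ on $V_\sigma$, so $\Theta_\sigma$ is univalent. The last assertion follows from {\sc Rouch\'e}'s theorem. \Qed

\end{document}
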